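\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathpazo}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{openProblem}[theorem]{Open Problem}

\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\vecx}{\mathbf{x}}
\newcommand{\vecy}{\mathbf{y}}
\newcommand{\ESym}{\mathrm{ESym}}
\newcommand{\res}{\mathsf{residue}}
\newcommand{\wrk}{\mathsf{wrk}}
\newcommand{\trunc}{\mathrm{trunc}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\ip}[1]{\langle #1,q\rangle}
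\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Homogeneous depth-five lower bounds for the\\ elementary symmetric polynomials via residues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, over any field of characteristic zero, a homogeneous depth-five circuit for the elementary symmetric polynomial of degree $d$ in $n\ge d^3$ variables has size $d^{\Omega(\sqrt{\log d})}$. Nisan and Wigderson \cite{NW97} settled depth three, and no superpolynomial bound was known even at depth four. These polynomials have general depth-three formulas of size $O(n^2)$. Hence the conversion of depth-three circuits to homogeneous depth-five circuits, which is the basic case of the homogenization step in \cite{LST21}, cannot be done at polynomial cost. Our proof builds on the \emph{residue} of Amireddy, Garg, Kayal, Saha and Thankey \cite{AGKST22}. We use it with many kinds of derivatives at once. A product of homogeneous polynomials may then have large rank, but only for a narrow range of the orders of derivatives, whereas the elementary symmetric polynomial has large rank over a wide range.
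\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

An arithmetic circuit is \emph{homogeneous} if each of its gates computes a homogeneous polynomial. Many lower bound proofs begin by making a circuit homogeneous, so it matters how much this costs. The standard test case is the elementary symmetric polynomial
\[
\ESym_{n,d}(z_1,\dots,z_n):=\sum_{S\subseteq[n],\ |S|=d}\ \prod_{i\in S}z_i .
\]
Over an infinite field it has a depth-three formula of size $O(n^2)$, by an interpolation argument of Ben-Or (see \cite{SW01}). In contrast, Nisan and Wigderson \cite{NW97} showed that in characteristic zero its homogeneous depth-three circuits have size at least $2^{-d}\binom{n}{\lfloor d/2\rfloor}$. A second layer of product gates helps a great deal: Newton's identities give a homogeneous depth-four formula of size $2^{O(\sqrt d)}n$ \cite{SW01,HY11}. This is polynomial for $d=O(\log^2n)$. For larger $d$, neither a polynomial upper bound nor a superpolynomial lower bound was known.

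\begin{openProblem}\label{open:esym}
In characteristic zero, do the elementary symmetric polynomials have homogeneous depth-four circuits of polynomial size? Do they have such circuits of depth five?
\end{openProblem}

The homogeneous complexity of $\ESym_{n,d}$ has been studied since \cite{NW97}, and depth four is the first case beyond that work. It is a blank entry in the table of lower bounds that closes \cite{HY11}, and \cite{FLMS17} obtained a bound when the bottom fan-in is restricted. The question for formulas of arbitrary depth is raised in \cite{HY11,FLMST23}.

Newton's identities also convert \emph{any} depth-three circuit of size $s$ for a homogeneous polynomial of degree $d$ into a homogeneous depth-five circuit of size $2^{O(\sqrt d)}\poly(s)$ \cite{SW01,GKKS16,LST21}. This is how Limaye, Srinivasan and Tavenas \cite{LST21} pass from homogeneous circuits to general ones.

\begin{openProblem}\label{open:hom}
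Can depth-three circuits be converted to homogeneous depth-five circuits with only a polynomial increase in size?
\end{openProblem}

\noindent\textbf{Why known lower bounds do not apply.} For homogeneous depth-five circuits, \cite{LST21} and \cite{AGKST22} prove bounds of the form $d^{-O(d)}n^{\Omega(\sqrt d)}$ and $2^{-O(d)}n^{\Omega(\sqrt d)}$. These are nontrivial only for $d=O(\log^2n)$, where $\ESym_{n,d}$ is easy. A recent work \cite{OAI26} reaches large degrees and proves $n^{\Omega(\sqrt n)}$ for iterated matrix multiplication. All three works show that every product in the circuit falls short of full rank by a factor $n^{\Omega(\sqrt d)}$. Newton's identities then force $\ESym_{n,d}$ to be far from full rank as well. So a solution to either problem has to gain from the \emph{number} of terms in Newton's expansion.

\subsection{Our Results}

We answer both problems in the negative. The size of a circuit is its number of gates, and no fan-in is restricted.

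\begin{theorem}[\textbf{Lower bound for the elementary symmetric polynomials}]\label{thm:main}
There is a constant $\epsilon>0$ such that the following holds for all sufficiently large $d$ and all $n\ge d^3$. Over any field of characteristic zero, every homogeneous $\Sigma\Pi\Sigma\Pi\Sigma$ circuit computing $\ESym_{n,d}$ has size at least $d^{\,\epsilon\sqrt{\log d}}$.

In particular, for $d=\lfloor n^{1/3}\rfloor$ the size is $n^{\Omega(\sqrt{\log n})}$.
\end{theorem}

\begin{corollary}[\textbf{Homogenization has a superpolynomial cost}]\label{cor:hom}
Over any field of characteristic zero there is a family of homogeneous $n$-variate polynomials $f_n$ with the following properties.
\begin{enumerate}
\item $f_n$ has a depth-three formula of size $O(n^2)$.
\item For a new variable $z_0$ and some $r\le n$, the polynomial $z_0^{\,r}f_n$ has a homogeneous depth-three formula of size $O(n^2)$.
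\item Every homogeneous depth-five circuit for $f_n$ has size $n^{\Omega(\sqrt{\log n})}$.
\end{enumerate}
\end{corollary}

\begin{remark} We comment on the scope of these results.
\begin{enumerate}
\item Depth-four circuits are a special case, so the theorem covers them too. The bound is superpolynomial in $n$ throughout the range $2^{\omega(\log^{2/3}n)}\le d\le n^{1/3}$.
\item Corollary~\ref{cor:hom} shows that polynomial-size homogeneous depth-five circuits are not closed under division by a power of a variable.
\item The bound is quasipolynomial, and we do not match the upper bound $2^{O(\sqrt d)}n$. We prove nothing for circuits with three or more layers of product gates.
\end{enumerate}
\end{remark}

\subsection{Techniques and proof overview}

The idea we take from \cite{AGKST22} is this. When $k$ derivatives are applied to a product $Q_1\cdots Q_t$ of degree $d$, the rank can be full only if each $Q_j$ receives its proportional share $\frac kd\deg Q_j$ of them. The shares are usually not integers. The total rounding error, which they call the \emph{residue}, measures the loss in rank. Our proof uses this idea in three steps.

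\medskip
\noindent\textbf{Step 1: Many kinds of derivatives.} We use $c\approx\sqrt{\log d}$ groups of variables for derivatives and give group $a$ a weight $q_a$. The weights are generic integers close to $L\approx d^{1/5}$. A monomial has a \emph{type} $\kappa\in\N^c$, which lists its degrees in these groups, and an \emph{imbalance} $\sum_a\kappa_aq_a-(\text{its degree})$. A polynomial of imbalance zero acts on a graded algebra by differentiation and multiplication, and we measure its rank. As in \cite{AGKST22,OAI26}, a factor of large imbalance forces this rank to be small.

With one group of variables, only one type of degree $d$ has imbalance zero. With $c$ groups there are $d^{\Omega(c)}$ such types. Our measure $\Gamma$ is the \emph{average}, over these types, of the rank of the corresponding part of the polynomial.

\medskip
\noindent\textbf{Step 2: A product is useful for few types.} Consider a product feeding into the output gate. If one factor has degree much larger than $cL$, we expand it into products of linear forms, and these have a large residue. Otherwise all factors have degree $O(cL)$. Such a product can have nearly full rank for some types. We show that these types lie in a small box.

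Summing over all ways to distribute the derivatives among $t$ factors would cost $2^{\Omega(t)}$, far more than we can afford. Instead we group the factors by degree and apply Newton's identities \emph{to the factors}. This replaces a product of distinct polynomials by power sums $\sum_iQ_i^m$, and a power is easy to analyse. Because the weights are generic, all parts of $Q_i^m$ with small residue and imbalance zero have nearly the same type per factor. We then collect the remaining parts by the sign of their imbalance, and find that only a few of them can occur together.

\medskip
\noindent\textbf{Step 3: $\ESym$ is useful for all types.} Using roots of unity, we project $\ESym_{n,d}$ to the degree-$d$ part of $\prod_{a,i}(1-(x_{a,i}+y_{a,i})^{q_a})$. Each relevant part of this polynomial acts as a tensor product of inclusion matrices, so it has large rank.

\medskip
\noindent\textbf{Where homogeneity is used.} The error in Step 2 is proportional to the number of factors. In a homogeneous product we can merge factors until only about $d/L$ remain. The products in Ben-Or's formula have $n$ factors each, and merging them destroys the degree bound that Step 2 needs.

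\subsection{Prior Work}

\noindent\textbf{Elementary symmetric polynomials.} Nisan and Wigderson \cite{NW97} conjectured that homogeneous formulas for $\ESym_{n,d}$ need size $n^{\Omega(\log d)}$. Hrube\v{s} and Yehudayoff \cite{HY11} refuted this with formulas of size $d^{O(\log d)}n$. They also proved superpolynomial lower bounds for formulas that are both homogeneous and multilinear. Fournier, Limaye, Mahajan and Srinivasan \cite{FLMS17} estimated the shifted partials of $\ESym_{n,d}$ for $d<\log n/\log\log n$, and deduced a lower bound for homogeneous depth-four formulas with bounded bottom fan-in. Inclusion matrices appear in both \cite{NW97} and \cite{FLMS17}. The use of roots of unity to project $\ESym_{n,d}$ goes back to Shpilka \cite{Shp02}.

\medskip
\noindent\textbf{The cost of homogeneity.} Kumar and Saptharishi \cite{KS16} separated general depth-three circuits from homogeneous depth-\emph{four} circuits. Their polynomial has small homogeneous depth-five circuits. Their result does not give a bound for $\ESym_{n,d}$, since depth four is not preserved by linear substitutions. Fournier, Limaye, Srinivasan and Tavenas \cite{FLST24} proved lower bounds at every depth for \emph{weighted} homogeneous formulas, in which variables have different degrees. Our hard polynomial is in the spirit of theirs, with $(x_{a,i}+y_{a,i})^{q_a}$ in the role of a variable of degree $q_a$. The difficulty in the unweighted setting is that the circuit may break such a block apart.

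\medskip
\noindent\textbf{Rank measures for low depth.} Shifted partials were introduced in \cite{Kay12,GKKS14}. Imbalance as a source of lower bounds is due to \cite{LST21}, as is the case distinction on whether a product has a factor of high degree. The residue, which lets one work with homogeneous circuits directly, is from \cite{AGKST22}. We take from \cite{OAI26} the view of a polynomial as a commuting family of derivatives and multiplications, whose rank is bounded by a small intermediate space (Lemma~\ref{lem:heavy} below). What is new here is the average over types and the structure theorem of Section~\ref{sec:structure}. Superpolynomial lower bounds for general circuits were announced very recently (see the account in \cite{Raz26}). They do not apply to $\ESym_{n,d}$, which has small circuits.

\medskip
\noindent\textbf{Organization.} Section~\ref{sec:prelim} fixes the parameters and defines the measure. Section~\ref{sec:structure} describes products of homogeneous polynomials. Section~\ref{sec:lb} bounds the measure of circuits and of the hard polynomial, and proves the results above. Three elementary lemmas are proved in the appendices.

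\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}

\noindent\textbf{Basics.} Logarithms are to base $2$, and $\N$ contains $0$. We write $[a..b]$ for the set of integers in $[a,b]$, and $[b]$ for $[1..b]$. The field $\F$ has characteristic zero. A circuit over $\F$ is also a circuit over its algebraic closure, so we assume that $\F$ is algebraically closed.

\medskip
\noindent\textbf{Parameters.} The degree $d$ is sufficiently large throughout. By Bertrand's postulate, fix a prime $L$ with $L^5\le d\le32L^5$. Put
\[
c:=\Big\lfloor\tfrac1{50}\sqrt{\log L}\Big\rfloor,\qquad W:=10cL,\qquad \theta:=L^{1/L},\qquad \eta:=L^{-1/8},
\]
\[
G:=2^{103c},\qquad D:=2^{104c},\qquad M:=\lceil(4cd/L)^2\rceil,\qquad N:=4L^3M .
\]
Then $c$ tends to infinity with $d$, while $2^{O(c)}=L^{o(1)}$. Moreover
\begin{equation}\label{eq:D}
D\le(2D+1)^c\le2^{105c^2}\le L^{1/20}.
\end{equation}

We need weights with no short linear relations. The next lemma is a union bound, proved in Appendix~\ref{app:weights}.

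\begin{lemma}[\textbf{Generic weights}]\label{lem:weights}
There is a vector $q=(q_1,\dots,q_c)$, with $q_1=L$ and $q_2,\dots,q_c\in[(L+1)..(2L-1)]$, such that the following hold for all $\delta,\delta'\in\Z^c$.
\begin{enumerate}
\item If $0<\norm\delta_1\le100c$, then $|\ip\delta|\ge L/G$.
\item If $0<\norm\delta_1\le D$, then $|\ip\delta|\ge L^{15/16}$.
\item If $\norm\delta_1,\norm{\delta'}_1\le D$, and $m,m'\in[L^{1/3}]$ satisfy $m'\ip\delta=m\ip{\delta'}$, then $m'\delta=m\delta'$.
\end{enumerate}
\end{lemma}
We fix such a $q$ from now on.

\medskip
\noindent\textbf{Types and imbalance.} We work in $\F[\vecx,\vecy]$, with variables $x_{a,i}$ and $y_{a,i}$ for $a\in[c]$ and $i\in[N]$. The \emph{type} of a monomial is the vector $\kappa\in\N^c$ in which $\kappa_a$ is its total degree in $x_{a,1},\dots,x_{a,N}$. A monomial of type $\kappa$ and degree $J$ has \emph{imbalance} $\ip\kappa-J$. Imbalance is an integer. Both type and imbalance add when monomials are multiplied.

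A polynomial is \emph{heavy} if all its monomials have imbalance at least $W$, or all have imbalance at most $-W$. The zero polynomial is heavy.

\begin{definition}[\textbf{Residue}]\label{def:res}
For $\kappa\in\N^c$ and positive integers $d_1,\dots,d_t$, let
\[
\res_\kappa(d_1,\dots,d_t):=\frac12\min\ \sum_{j=1}^t\big|\ip{\kappa^{(j)}}-d_j\big|,
\]
where the minimum is over $\kappa^{(1)},\dots,\kappa^{(t)}\in\N^c$ with sum $\kappa$. We write $\res_\kappa(J^{\times m})$ when the argument consists of $m$ copies of $J$.
\end{definition}
With a single weight $q_1=d/k$, and with the $\kappa^{(j)}$ allowed to be arbitrary integers, this is $q_1$ times the residue of \cite{AGKST22}.

\subsection{Complexity measure}

Let $A$ be the quotient of $\F[\vecx,\vecy]$ by the ideal generated by all $x_{a,i}^2$ and $y_{a,i}^{q_a}$. The monomials outside this ideal form a finite basis of $A$. Let $A_\ell$ be the span of the basis monomials of imbalance $\ell$, and let $Z:=\sum_{\ell\in\Z}\theta^\ell\dim A_\ell$. Polynomials act on $A$ by multiplication.\footnote{On $\F[x]/(x^2)$, multiplication by $x$ becomes differentiation when the two basis vectors are exchanged. So these maps differentiate in $\vecx$ and shift in $\vecy$, as shifted partials do.}

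We next choose the types over which to average. For each $(\kappa_3,\dots,\kappa_c)\in[0..\frac d{4cL}]^{c-2}$ we have $d-\sum_{a\ge3}\kappa_aq_a\ge d/2\ge q_1q_2$. As $q_1$ and $q_2$ are coprime, there are $\kappa_1,\kappa_2\in\N$ with $\ip\kappa=d$. Fix one such pair for each $(\kappa_3,\dots,\kappa_c)$, and let $\cK\subseteq\N^c$ be the resulting set of types.

\begin{definition}[\textbf{The measure}]
If all monomials of $g$ have imbalance $0$, the \emph{weighted rank} of $g$ is
\[
\wrk(g):=\frac1Z\sum_{\ell\in\Z}\theta^\ell\dim(g\cdot A_\ell).
\]
For any $f\in\F[\vecx,\vecy]$ and $\kappa\in\cK$, let $f_\kappa$ be the sum of the terms of $f$ of degree $d$ and type $\kappa$. These terms have imbalance $0$. Define
\[
\Gamma(f):=\frac1{|\cK|}\sum_{\kappa\in\cK}\wrk(f_\kappa).
\]
\end{definition}

Rank is subadditive and $\wrk\le1$, which gives the following.

\begin{proposition}\label{prop:basic}
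For all $f,g\in\F[\vecx,\vecy]$ we have $\Gamma(f+g)\le\Gamma(f)+\Gamma(g)$. Also, $\Gamma(f)$ is at most the fraction of $\kappa\in\cK$ with $f_\kappa\ne0$.
\end{proposition}

\begin{lemma}[\textbf{Multiples of heavy polynomials have small measure}]\label{lem:heavy}
If $f$ lies in an ideal generated by $r$ heavy polynomials, then $\Gamma(f)\le r\cdot L^{6-4c}$.
\end{lemma}

\begin{proof}
Write $f=\sum_{j=1}^rh_jg_j$ with each $h_j$ heavy. Split each $h_j$ into parts of a single degree and a single type. Parts of degree more than $d$ do not contribute to any $f_\kappa$, and at most $(d+1)^{c+1}\le L^{6c+6}$ parts of $h_j$ remain. So each $f_\kappa$ is a sum of at most $rL^{6c+6}$ products $hg$, where all monomials of $h$ have the same imbalance $w$ with $|w|\ge W$, and all monomials of $g$ have imbalance $-w$.

One of $h$ and $g$ maps $A_\ell$ into $A_{\ell+|w|}$ for every $\ell$. Applying that factor first gives $\dim(hg\cdot A_\ell)\le\dim A_{\ell+|w|}$. Hence
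\[
\wrk(hg)\le\frac1Z\sum_\ell\theta^\ell\dim A_{\ell+|w|}=\theta^{-|w|}\le\theta^{-W}=L^{-10c}.
\]
Summing over the products, $\wrk(f_\kappa)\le rL^{6-4c}$ for every $\kappa\in\cK$.
\end{proof}

\subsection{Homogeneous depth-five circuits}

A $\Sigma\Pi\Sigma\Pi\Sigma$ circuit has five alternating layers of sum and product gates, with a sum gate at the output. Sum gates compute arbitrary linear combinations, and gates may be shared. Suppose such a circuit is homogeneous, has size $s$, and computes a nonzero polynomial $f$ of degree $d$. At each sum gate we may discard the children whose degree differs from that of the gate, since they cancel. We may also absorb constant factors. Then
\begin{equation}\label{eq:circuit}
f=T_1+\dots+T_{s'},\qquad s'\le s,
\end{equation}
where
\begin{itemize}
\item each $T_i$ is a product of homogeneous polynomials whose degrees are positive and sum to $d$, and
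\item each such factor, of degree $J$ say, is a sum of at most $s$ products of $J$ linear forms.
\end{itemize}
This is all we use about the circuit. The description is preserved when linear forms are substituted for the variables, after dropping any terms that become zero.

\subsection{Elementary symmetric polynomials}

We use the following theorem of Gottlieb.

\begin{fact}[\cite{Got66}]\label{fact:got}
Let $0\le r\le r'\le m$. Consider the $0/1$ matrix with rows indexed by the $r$-subsets of $[m]$ and columns by the $r'$-subsets, with a $1$ exactly when the row is contained in the column. In characteristic zero it has rank $\min\{\binom mr,\binom m{r'}\}$.
\end{fact}

Appendix~\ref{app:rank} derives this consequence.

\begin{lemma}\label{lem:rank}
For $m\ge1$ and $0\le k\le m$, multiplication by $\ESym_{m,k}(u_1,\dots,u_m)$ on the algebra $\F[u_1,\dots,u_m]/(u_1^2,\dots,u_m^2)$ has rank at least $2^m(1-k/\sqrt m)$.
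\end{lemma}

\section{Structure of a product of homogeneous polynomials}\label{sec:structure}

In this section we describe products modulo heavy polynomials, which the measure hardly sees. A long product of linear forms is zero modulo a few of them. A product of polynomials of low degree becomes a polynomial whose types are close to one another.

\begin{lemma}[\textbf{Long products of linear forms}]\label{lem:linear}
A product of at least $3W$ linear forms lies in an ideal generated by at most $L$ heavy polynomials.
\end{lemma}

\begin{proof}
Let $b:=\lfloor L/2\rfloor$ and $m:=\lceil W/b\rceil$. Then $m\le26c$ and $2mb\le2W+L\le3W$. So the product is a multiple of $B_1\cdots B_{2m}$, where each $B_j$ is homogeneous of degree $b$. A monomial of degree $b$ has imbalance $-b$ if its type is zero. Otherwise its imbalance is at least $L-b\ge b$. Write $B_j=B_j^-+B_j^+$ according to these two cases.

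Each term in the expansion of $\prod_j(B_j^-+B_j^+)$ has $m$ factors with the same sign. Hence the product lies in the ideal generated by $\prod_{j\in S}B_j^+$ and $\prod_{j\in S}B_j^-$ for $S\subseteq[2m]$ with $|S|=m$. These polynomials are heavy, as $mb\ge W$. Their number is at most $2\cdot4^m\le L$.
\end{proof}

The next lemma is where the choice of weights matters. It says that if a type can be shared among $m$ factors of degree $J$ with small residue, then the average share is essentially determined by $J$. The proof is in Appendix~\ref{app:pin}.

\begin{lemma}[\textbf{Low residue determines the type}]\label{lem:pin}
For each $J\in[3W]$ there is a vector $v_J\in\R^c$ such that, whenever $m\ge1$ and $\kappa\in\N^c$ satisfy $\res_\kappa(J^{\times m})<W$,
\begin{enumerate}
\item $\norm{\kappa-mv_J}_\infty\le L$, and
\item if also $\ip\kappa=mJ$, then $\norm{\kappa-mv_J}_\infty\le\eta m$.
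\end{enumerate}
\end{lemma}

The following is our main structural lemma.

\begin{lemma}[\textbf{Products of polynomials of equal degree}]\label{lem:equal}
Let $Q_1,\dots,Q_t$ be homogeneous of the same degree $J\in[3W]$. There are a polynomial $R$, and an ideal $I$ generated by at most $4t^2$ heavy polynomials, such that $Q_1\cdots Q_t\equiv R\pmod I$ and the type $\kappa$ of every monomial of $R$ satisfies
\[
\norm{\kappa-tv_J}_\infty\le\eta t+2WL .
\]
\end{lemma}

\begin{proof}
We first describe the idea. Suppose all monomials of a polynomial $g$ have nonnegative imbalance. Then one heavy generator removes all of them that have imbalance $W$ or more, however many terms $g$ has. The same is true for nonpositive imbalance. We therefore write $Q_1\cdots Q_t$ in terms of a few polynomials of constant sign. The binomial theorem does this for a power, and Newton's identities reduce the product to powers.

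For a polynomial $g$, let $\trunc(g)$ be the sum of its terms whose imbalance has absolute value less than $W$. If the imbalances in $g$ are all nonnegative or all nonpositive, then $g-\trunc(g)$ is heavy. We build $I$ in two stages.

\medskip
\noindent\emph{Power sums.} Write $Q_i=Q_i^++Q_i^-$, where $Q_i^+$ has the terms of nonnegative imbalance and $Q_i^-$ has the rest. For $i,j\in[t]$, put the heavy polynomials
\[
(Q_i^+)^j-\trunc\big((Q_i^+)^j\big)\qquad\text{and}\qquad(Q_i^-)^j-\trunc\big((Q_i^-)^j\big)
\]
into $I$. These are $2t^2$ generators. For $m\in[t]$, the power sum $p_m:=\sum_iQ_i^m$ is congruent modulo $I$ to
\[
\widetilde p_m:=\sum_{i=1}^t\sum_{j=0}^m\binom mj\,\trunc\big((Q_i^+)^j\big)\cdot\trunc\big((Q_i^-)^{m-j}\big).
\]
Every monomial of $\widetilde p_m$ is a product of $m$ monomials of degree $J$. The nonnegative imbalances among them sum to less than $W$, and the negative ones sum to more than $-W$. So
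\begin{equation}\label{eq:cheap}
\text{every monomial of }\widetilde p_m\text{ has degree }mJ\text{ and a type }\kappa\text{ with }\res_\kappa(J^{\times m})<W.
\end{equation}

\noindent\emph{From power sums to the product.} Let $\xi$ be a formal variable, and let $[\xi^t]$ denote the coefficient of $\xi^t$. Newton's identities, in generating function form, give
\[
Q_1\cdots Q_t=[\xi^t]\prod_{i=1}^t(1+\xi Q_i)=[\xi^t]\exp\Big(\sum_{m=1}^t\frac{(-1)^{m-1}}m\,p_m\,\xi^m\Big).
\]
The right side is a polynomial in $p_1,\dots,p_t$ with rational coefficients. So we may replace each $p_m$ by $\widetilde p_m$ modulo $I$. Write
\[
\sum_{m=1}^t\frac{(-1)^{m-1}}m\,\widetilde p_m\,\xi^m=Y^++Y^0+Y^-,
\]
where the three parts contain the terms of positive, zero and negative imbalance. For $\sigma\in\{+,0,-\}$ let $E_j^\sigma:=[\xi^j]\exp(Y^\sigma)$. Then
\[
Q_1\cdots Q_t\equiv\sum_{j_++j_0+j_-=t}E^+_{j_+}E^0_{j_0}E^-_{j_-}\pmod I .
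\]
The imbalances in $E_j^+$ are nonnegative and those in $E_j^-$ are nonpositive. For $j\in[t]$, add the heavy polynomials $E_j^+-\trunc(E_j^+)$ and $E_j^--\trunc(E_j^-)$ to $I$. Now $I$ has $2t^2+2t\le4t^2$ generators, and $Q_1\cdots Q_t$ is congruent modulo $I$ to
\[
R:=\sum_{j_++j_0+j_-=t}\trunc(E^+_{j_+})\cdot E^0_{j_0}\cdot\trunc(E^-_{j_-}).
\]

\noindent\emph{The types in $R$.} A monomial of $R$ is a product $\mu_1\cdots\mu_r$, where $\mu_k$ is a monomial of $\widetilde p_{m_k}$ and $m_1+\dots+m_r=t$. The $\mu_k$ of positive imbalance come from $\trunc(E^+_{j_+})$, so their imbalances are positive integers with sum less than $W$. Hence there are fewer than $W$ of them. Likewise, fewer than $W$ of the $\mu_k$ have negative imbalance.

By \eqref{eq:cheap} and Lemma~\ref{lem:pin}, the type of $\mu_k$ is within distance $\eta m_k$ of $m_kv_J$ if $\mu_k$ has imbalance zero, and within distance $L$ otherwise. Adding these bounds proves the lemma.
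\end{proof}

We now allow the factors to have different degrees.

\begin{lemma}[\textbf{Products of polynomials of low degree}]\label{lem:low}
Let $T$ be a product of homogeneous polynomials whose degrees lie in $[3W]$ and sum to $d$. There are a vector $v\in\R^c$, a polynomial $R$, and an ideal $I$ generated by at most $4d^2$ heavy polynomials, such that $T\equiv R\pmod I$ and the type $\kappa$ of every monomial of $R$ satisfies $\norm{\kappa-v}_\infty\le2\eta d/L$.
\end{lemma}

\begin{proof}
As long as two factors have degree less than $L$, replace them by their product, which has degree less than $2L\le3W$. At the end,
\[
T=Q_0\cdot\prod_{J\in[L..3W]}T_J ,
\]
where $Q_0$ has degree less than $L$ (possibly $Q_0=1$), and $T_J$ is a product of $t_J\ge0$ homogeneous polynomials of degree $J$. Comparing degrees, $\sum_Jt_J\le d/L$.

Apply Lemma~\ref{lem:equal} to each $T_J$ with $t_J\ge1$, obtaining $R_J$ and $I_J$. Let
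\[
R:=Q_0\prod_JR_J,\qquad I:=\sum_JI_J,\qquad v:=\sum_Jt_Jv_J .
\]
Then $T\equiv R\pmod I$, and $I$ has at most $\sum_J4t_J^2\le4d^2$ heavy generators. The type of a monomial of $Q_0$ has all entries less than $L$. So every type $\kappa$ occurring in $R$ satisfies
\[
\norm{\kappa-v}_\infty\le L+\eta\sum_Jt_J+3W\cdot2WL\le\frac{\eta d}L+601c^2L^3\le\frac{2\eta d}L .
\]
The last step uses $\eta d/L\ge L^{31/8}$.
\end{proof}

\section{Lower bound for homogeneous depth-five circuits}\label{sec:lb}

We bound $\Gamma$ from above for circuits, and from below for a projection of $\ESym_{n,d}$.

\subsection{Depth-five circuits have small measure}

\begin{lemma}[\textbf{Upper bounding the measure of a circuit}]\label{lem:upper}
If $f\in\F[\vecx,\vecy]$ has the form \eqref{eq:circuit}, then
\[
\Gamma(f)\le s\cdot\max\big\{L^{-c/10},\ s\cdot L^{7-4c}\big\}.
\]
\end{lemma}

\begin{proof}
By subadditivity it suffices to bound $\Gamma(T)$ for one term $T$ of \eqref{eq:circuit}.

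\medskip
\noindent\textbf{Case 1:} Some factor of $T$ has degree at least $3W$. That factor is a sum of at most $s$ products of at least $3W$ linear forms. By Lemma~\ref{lem:linear}, $T$ lies in an ideal generated by at most $sL$ heavy polynomials. Lemma~\ref{lem:heavy} gives $\Gamma(T)\le sL^{7-4c}$.

\medskip
\noindent\textbf{Case 2:} All factors of $T$ have degree less than $3W$. Take $v$, $R$ and $I$ from Lemma~\ref{lem:low}. Since $4d^2\le L^{11}$, Lemma~\ref{lem:heavy} gives $\Gamma(T-R)\le L^{17-4c}$.

For a uniformly random $\kappa\in\cK$, the coordinates $\kappa_3,\dots,\kappa_c$ are independent, and each is uniform on a set of at least $d/(4cL)$ integers. If $R_\kappa\ne0$, then each of them lies in a fixed interval of length $4\eta d/L$. Such an interval contains at most $5\eta d/L$ integers. By Proposition~\ref{prop:basic},
\[
\Gamma(R)\le(20c\eta)^{c-2}\le L^{-(c-2)/9}.
\]
As $c$ is large, $\Gamma(T)\le L^{-(c-2)/9}+L^{17-4c}\le L^{-c/10}$.
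\end{proof}

\subsection{The hard polynomial}

Let $H$ be the homogeneous part of degree $d$ of
\[
\prod_{a\in[c]}\ \prod_{i\in[N]}\big(1-(x_{a,i}+y_{a,i})^{q_a}\big).
\]

\begin{lemma}[\textbf{$H$ is a projection of $\ESym$}]\label{lem:proj}
For every $n\ge d^3$, the polynomial $H$ is obtained from $\ESym_{n,d}$ by substituting linear forms for the variables.
\end{lemma}

\begin{proof}
Use one variable for each triple $(a,i,\omega)$ with $a\in[c]$, $i\in[N]$ and $\omega^{q_a}=1$. The number of triples is at most
\[
2cLN=8cL^4M\le136c^3L^2d^2\le d^3 .
\]
Replace the variable of $(a,i,\omega)$ by $-\omega(x_{a,i}+y_{a,i})$, and all other variables by $0$. Now $\ESym_{n,d}$ is the degree-$d$ part of $\prod_j(1+z_j)$, and $\prod_{\omega^{q_a}=1}(1-\omega z)=1-z^{q_a}$. The lemma follows.
\end{proof}

\begin{lemma}[\textbf{$H$ as a hard polynomial}]\label{lem:hard}
For every $\kappa\in\cK$ we have $\wrk(H_\kappa)\ge1/2$. Hence $\Gamma(H)\ge1/2$.
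\end{lemma}

\begin{proof}
Let $u_{a,i}:=x_{a,i}\,y_{a,i}^{q_a-1}$. This monomial has degree $q_a$ and imbalance $0$, and its type is the $a$-th unit vector. In $A$ we have $(x_{a,i}+y_{a,i})^{q_a}=q_au_{a,i}$. The ideal defining $A$ is generated by monomials, so passing to $A$ commutes with taking the part of a given degree and type. Therefore, in $A$,
\begin{equation}\label{eq:Hk}
H_\kappa=\prod_{a\in[c]}(-q_a)^{\kappa_a}\,\ESym_{N,\kappa_a}(u_{a,1},\dots,u_{a,N}).
\end{equation}

\noindent\emph{Splitting $A$ into cells.} A basis monomial of $A$ chooses, for each pair $(a,i)$, a factor $x_{a,i}^\alpha y_{a,i}^\beta$ with $\alpha\in\{0,1\}$ and $\beta\in[0..(q_a-1)]$. Call $(a,i)$ \emph{active} in the monomial if this factor is $1$ or $u_{a,i}$. Multiplication by $u_{a,i}$ sends the factor $1$ to $u_{a,i}$, and sends every other factor to $0$.

Put two basis monomials in the same \emph{cell} if they have the same active pairs and the same factors at all other pairs. All monomials of a cell have the same imbalance, and the span of a cell is invariant under every $u_{a,i}$. So $H_\kappa$ acts block-diagonally, with one block for each cell.

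Consider a cell with $M_a$ active pairs of the form $(a,i)$, for each $a\in[c]$. By \eqref{eq:Hk}, its block is a nonzero multiple of the tensor product, over $a$, of the maps in Lemma~\ref{lem:rank} with $m=M_a$ and $k=\kappa_a$. Call the cell \emph{good} if $M_a\ge M$ for all $a$. Since $\kappa_a\le d/L\le\sqrt M/(4c)$, the rank of the block of a good cell is at least a fraction $(1-\frac1{4c})^c\ge\frac34$ of its dimension.

\medskip
\noindent\emph{Most of the weight lies on good cells.} Choose a random basis monomial, giving probability $\theta^\ell/Z$ to each monomial of imbalance $\ell$. By the definition of $\wrk$,
\begin{equation}\label{eq:good}
\wrk(H_\kappa)\ge\tfrac34\cdot\Pr[\text{the monomial lies in a good cell}].
\end{equation}
Under this distribution the factors at different pairs are independent. The pair $(a,i)$ is active with probability $2/Z_a$, where
\[
Z_a:=(1+\theta^{q_a-1})\sum_{\beta=0}^{q_a-1}\theta^{-\beta}\le2L^2\cdot2L=4L^3 .
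\]
Thus $M_a$ is a binomial random variable with mean $\lambda_a\ge N/(2L^3)=2M$. By Chebyshev's inequality, $\Pr[M_a<M]\le4/\lambda_a\le2/M$. The probability in \eqref{eq:good} is therefore at least $1-2c/M\ge2/3$, and $\wrk(H_\kappa)\ge1/2$.
\end{proof}

\subsection{Putting everything together: the depth-five lower bound}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose $\ESym_{n,d}$, with $n\ge d^3$, has a homogeneous $\Sigma\Pi\Sigma\Pi\Sigma$ circuit of size $s$. By Lemma~\ref{lem:proj}, $H$ has the form \eqref{eq:circuit} with the same $s$. Lemmas~\ref{lem:upper} and~\ref{lem:hard} give
\[
\tfrac12\le\Gamma(H)\le\max\big\{sL^{-c/10},\ s^2L^{7-4c}\big\}.
\]
In either case $s\ge\frac12L^{c/10}$. Since $L=\Theta(d^{1/5})$ and $c=\Theta(\sqrt{\log d})$, this is $d^{\Omega(\sqrt{\log d})}$. No constant in the proof depends on the field.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hom}]
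Let $d:=\lfloor n^{1/3}\rfloor$ and $f_n:=\ESym_{n,d}$. Item 3 is Theorem~\ref{thm:main}. For the other two items we use Ben-Or's identity
\[
\prod_{i=1}^n(z_0+\xi z_i)=\sum_{k=0}^n\xi^k\,z_0^{\,n-k}\,\ESym_{n,k}(z_1,\dots,z_n).
\]
Interpolating at $n+1$ values of $\xi$ expresses $z_0^{\,n-d}f_n$ as a linear combination of $n+1$ products of $n$ linear forms, each in at most two variables. This proves Item 2. Setting $z_0=1$ proves Item 1.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have shown that two layers of homogeneous products do not suffice to compute the elementary symmetric polynomials efficiently in characteristic zero. The residue was designed to show that a product has small rank. Here it locates the few types at which a product can have large rank.

Our bound is limited by the number of weights. Lemma~\ref{lem:weights} excludes $2^{\Theta(c^2)}$ relations among integers of size about $L$, which restricts $c$ to $O(\sqrt{\log L})$.

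\medskip
\noindent\textbf{Problem 1.} Do homogeneous depth-four or depth-five circuits for $\ESym_{n,d}$ need size $2^{d^{\Omega(1)}}$?

\medskip
The depth restriction is used only to rule out factors of degree $3W$ or more. One more layer of products makes such factors cheap. For example, with $P_a:=\sum_iu_{a,i}$, the homogeneous polynomial $P_1^{q_2}+P_2^{q_1}$ has a small depth-four circuit and has two different types of imbalance zero. Lemma~\ref{lem:pin} fails at its degree, so a further idea is needed.

\medskip
\noindent\textbf{Problem 2.} In characteristic zero, prove a superpolynomial lower bound for $\ESym_{n,d}$ against homogeneous circuits of every constant depth.

\medskip
Finally, our projection needs many more variables than the degree. It therefore misses the central polynomial that \cite{HY11} asks about.

\medskip
\noindent\textbf{Problem 3.} Extend Theorem~\ref{thm:main} to $\ESym_{2d,d}$.

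\appendix

\section{Proofs from Section~\ref{sec:prelim}}

\subsection{Proof of Lemma~\ref{lem:weights}}\label{app:weights}

Let $q_1=L$, and choose $q_2,\dots,q_c$ independently and uniformly from $[(L+1)..(2L-1)]$. For every nonzero $\delta\in\Z^c$ and every real $r\in[0,L)$,
\begin{equation}\label{eq:anti}
\Pr\big[\,|\ip\delta|\le r\,\big]\le\frac{2r+1}{L-1}.
\end{equation}
Indeed, if $\delta_a\ne0$ for some $a\ge2$, then after the other weights are fixed, at most $2r+1$ values of $q_a$ cause the event. Otherwise $|\ip\delta|\ge L$. When $r\ge1$, the right side of \eqref{eq:anti} is at most $4r/L$.

\begin{enumerate}
\item At most $2^c\binom{101c}{c}\le2^{102c}$ integer vectors have $\norm\delta_1\le100c$. Take $r=L/G$ in \eqref{eq:anti}. Item 1 fails with probability at most $2^{102c}\cdot4/G=4\cdot2^{-c}$.
\item By \eqref{eq:D}, at most $L^{1/20}$ integer vectors have $\norm\delta_1\le D$. Take $r=L^{15/16}$. Item 2 fails with probability at most $4L^{1/20-1/16}$.
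\item There are at most $L^{1/10+2/3}$ tuples $(\delta,\delta',m,m')$. For each tuple with $m'\delta-m\delta'\ne0$, apply \eqref{eq:anti} to this vector with $r=0$. Item 3 fails with probability at most $L^{23/30}/(L-1)$.
\end{enumerate}
All three probabilities tend to $0$, so a suitable $q$ exists. \qed

\subsection{Proof of Lemma~\ref{lem:rank}}\label{app:rank}

The map sends the part of degree $r$ to the part of degree $r+k$, and there it is given by the matrix of Fact~\ref{fact:got}. So its rank is
\[
\sum_{r=0}^{m-k}\min\Big\{\binom mr,\binom m{r+k}\Big\}.
\]
Let $r_0:=\lfloor(m-k)/2\rfloor$. The minimum is $\binom mr$ for $r\le r_0$, and $\binom m{r+k}$ for $r>r_0$. The sum therefore contains every $\binom mj$ except the $k$ coefficients with $r_0<j\le r_0+k$. Each of these is at most $2^m/\sqrt m$. \qed

\section{Proofs from Section~\ref{sec:structure}}

\subsection{Proof of Lemma~\ref{lem:pin}}\label{app:pin}

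Fix $J\in[3W]$. For $\kappa\in\N^c$ let $w(\kappa):=\ip\kappa-J$. If $|w(\kappa)|\le2W$, then $\ip\kappa\le5W$, and so $\norm\kappa_1\le5W/L=50c$. Let $\kappa^*\in\N^c$ minimize $|w|$, and put $w^*:=w(\kappa^*)$. Some multiple of $q_1=L$ is within $L$ of $J$. Hence $|w^*|\le L$ and $\norm{\kappa^*}_1\le50c$.

Call a pair $(m,\kappa)$ \emph{cheap} if $\res_\kappa(J^{\times m})<W$, and \emph{balanced} if $\ip\kappa=mJ$. Its \emph{offset} is $\delta:=\kappa-m\kappa^*$. The pair is balanced exactly when
\begin{equation}\label{eq:bal}
\ip\delta=-mw^* .
\end{equation}
We first show that every cheap pair satisfies
\begin{equation}\label{eq:short}
m|w^*|<2W\qquad\text{and}\qquad\norm\delta_1\le D .
\end{equation}
Write $\kappa=\kappa^{(1)}+\dots+\kappa^{(m)}$ with $\sum_j|w(\kappa^{(j)})|<2W$. The first inequality follows from the minimality of $|w^*|$. For the second, note that $\norm{\kappa^{(j)}-\kappa^*}_1\le100c$ for every $j$. If $\kappa^{(j)}\ne\kappa^*$, then Item 1 of Lemma~\ref{lem:weights} gives
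\[
2|w(\kappa^{(j)})|\ge|w(\kappa^{(j)})|+|w^*|\ge|\ip{\kappa^{(j)}-\kappa^*}|\ge L/G .
\]
So at most $4WG/L=40cG$ of the $\kappa^{(j)}$ differ from $\kappa^*$. Hence $\norm\delta_1\le4000c^2G\le D$, which proves \eqref{eq:short}.

\medskip
\noindent\textbf{Case 1:} $|w^*|\le L^{3/4}$. Let $v_J:=\kappa^*$, so that $\kappa-mv_J=\delta$. The first assertion of the lemma holds because $D\le L$. Now let $(m,\kappa)$ be cheap and balanced. If $\delta=0$, the second assertion is trivial. Otherwise, \eqref{eq:bal} and Item 2 of Lemma~\ref{lem:weights} give
\[
mL^{3/4}\ge m|w^*|=|\ip\delta|\ge L^{15/16}.
\]
So $m\ge L^{3/16}$, and by \eqref{eq:D} we get $\eta m\ge L^{1/16}\ge D\ge\norm\delta_\infty$.

\medskip
\noindent\textbf{Case 2:} $|w^*|>L^{3/4}$. By \eqref{eq:short}, every cheap pair has $m<20cL^{1/4}\le L^{1/3}$. If no cheap pair is balanced, let $v_J:=\kappa^*$. The first assertion then holds as before, and the second is vacuous.

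Otherwise fix a cheap and balanced pair $(m',\kappa')$, with offset $\delta'$, and let $v_J:=\kappa'/m'$. For any cheap pair $(m,\kappa)$,
\[
\norm{\kappa-mv_J}_\infty=\Big\lVert\delta-\frac m{m'}\,\delta'\Big\rVert_\infty\le D(1+L^{1/3})\le L .
\]
If $(m,\kappa)$ is also balanced, then \eqref{eq:bal} gives $m'\ip\delta=-mm'w^*=m\ip{\delta'}$. By Item 3 of Lemma~\ref{lem:weights}, $m'\delta=m\delta'$, and so $\kappa=mv_J$. \qed

\end{document}
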